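\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\s}[1]{\mathsf{#1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Op}{Op}
\allowdisplaybreaks

\begin{document}
\title{Mass Renormalization and the Derivation of the\\ Vlasov--Maxwell Equations from Semi-Relativistic QED}
\author{Claude}
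\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We consider $N$ spinless fermions with relativistic kinetic energy, coupled to the quantized radiation field, in the semiclassical mean-field limit. The ultraviolet cutoff $\Lambda$ may diverge at any rate up to $N^{1-\delta}$. This is far beyond the Compton scale $N^{1/3}$ and almost at the inverse classical electron radius $N$. We derive the relativistic Vlasov--Maxwell system for point charges with a renormalized mass, whose square is the bare one plus the vacuum variance of the vector potential. The correction is of order one for $\Lambda\sim N^{2/3}$. For larger cutoffs it diverges and is cancelled by a counterterm. For arbitrary states of bounded energy per particle, every limit point is a superposition of global weak solutions. For states that concentrate on smooth data, the limit is the classical solution and the field converges in the energy norm.
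\end{abstract}

\section{Introduction}

Quantum electrodynamics (QED) is expected to reduce to classical electrodynamics when many charges and many photons are present. The rigorous derivations of this reduction treat the electron as an extended body. An ultraviolet cutoff stays fixed during the limit and reappears in the effective equations, whereas the equations of plasma physics contain no such parameter. To remove it, one has to deal with the self-interaction of the electron, which diverges with the cutoff and which physicists absorb into the mass. This article carries out that step for the dynamics of many fermions. We identify the mass renormalization and derive the relativistic Vlasov--Maxwell system for point charges.

The rest of this section defines the models and the notation. Section~\ref{s:main} states the results and relates them to earlier work. Section~\ref{s:proof} reduces them to three lemmas, which are established in Sections~\ref{s:field}--\ref{s:VM}.

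\subsection{The semi-relativistic Pauli--Fierz Hamiltonian}

We use the scaling of \cite{Le}: the speed of light is one, the charge is $N^{-1/2}$, and Planck's constant is $\eps=N^{-1/3}$. The Hilbert space is $L^2_{\rm as}(\R^{3N})\otimes\mathcal F$. Here $\mathcal F$ is the photon Fock space, with vacuum $\Omega$, annihilation operators $a_{k,i}$, real transverse polarization vectors $\epsilon_i(k)$, and field energy $H_f=\sum_{i=1,2}\int|k|\,a^*_{k,i}a_{k,i}\,dk$. The scaled transverse fields are
\begin{equation}\label{fields}
\hat A(x)=\frac{\eps^2}{(2\pi)^{3/2}}\sum_{i=1,2}\int\frac{\epsilon_i(k)}{\sqrt{2|k|}}\big(e^{ikx}a_{k,i}+e^{-ikx}a^*_{k,i}\big)dk,\qquad
\hat E=-i[H_f,\hat A],\qquad \hat B=\curl\hat A .
\end{equation}
We write $\hat E(\xi)=\int\xi\cdot\hat E$, and similarly for the other fields. For divergence-free test fields, $[\hat A(\xi),\hat E(\xi')]=-i\eps^4\int\xi\cdot\xi'$.

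Let $\kappa\in C_c^\infty(\{|k|<1\})$ be radial with $0\le\kappa\le1=\kappa(0)$. With $D=-i\nabla$, $p=\eps D$ and $\Phi=(4\pi|x|)^{-1}$, we set
\[
A=\kappa(D/\Lambda)\hat A,\qquad \Phi_N=\kappa(D/\Lambda)^2\Phi,\qquad \pi=p-A(x),\qquad Q=\pi^2+m_N^2 .
\]
The dynamics is $i\eps\partial_t\varrho_{N,t}=[H_N,\varrho_{N,t}]$, where $\varrho_{N,t}$ is a density matrix and
\begin{equation}\label{H}
H_N=\sum_{j=1}^NT_j+\frac1N\sum_{i<j}\Phi_N(x_i-x_j)+\eps H_f .
\end{equation}
The kinetic energy $T$ is the square root of $Q$, in the sense specified next.

\subsection{Assumptions on the cutoff and the bare mass}

The vacuum variance of the vector potential is
\[
\sigma_N^2=\la\Omega,A(x)^2\Omega\ra=c_\kappa\,\Lambda^2N^{-4/3},\qquad c_\kappa=(2\pi)^{-3}\int\kappa(k)^2|k|^{-1}dk .
\]

\begin{assumption}\label{ass}
There are $\delta>0$ and $M>0$ such that the cutoff $\Lambda=\Lambda_N$ and the squared bare mass $m_N^2\in\R$ satisfy
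\[
\Lambda\to\infty,\qquad \Lambda\le N^{1-\delta},\qquad M_N^2:=m_N^2+\sigma_N^2\to M^2 .
\]
\end{assumption}

For $\Lambda\gg N^{2/3}$ this forces $m_N^2\to-\infty$, so the square root has to be continued to negative arguments. We fix $s_0\in(0,M^2)$ and any smooth function $\mathfrak r>0$ on $\R$ that is constant for $s\le0$, equals $\sqrt s$ for $s\ge s_0$, and satisfies $\mathfrak r(s)^2\ge s$. We define
\[
T=\mathfrak r(Q),\qquad\text{so that}\qquad T^2=Q+\Theta(Q),\qquad \Theta(s)=\mathfrak r(s)^2-s\ge0 .
\]
If $m_N^2\ge s_0$, then $T=\sqrt{\pi^2+m_N^2}$ and \eqref{H} is the usual spinless semi-relativistic Pauli--Fierz Hamiltonian \cite{HH}. The limiting equations will not depend on the choice of $\mathfrak r$.

The operator $H_N$ is self-adjoint on the domain of $\sum_j|p_j|+H_f$. Indeed, $\Phi_N$ and $T-(\pi^2+1)^{1/2}$ are bounded, and
\[
(\pi^2+1)^{1/2}-(p^2+1)^{1/2}=\int_0^\infty e^{-s(\pi^2+1)^{1/2}}(A^2-2A\cdot p)\,e^{-s(p^2+1)^{1/2}}ds
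\]
is infinitesimally bounded with respect to $|p|+H_f$. To see this, estimate the integrand directly for small $s$, and write $A^2-2A\cdot p=-\pi\cdot A-A\cdot p$ for the remaining $s$. All commutators below are computed on smooth vectors with finitely many photons and extended by continuity.

\subsection{The relativistic Vlasov--Maxwell equations}

Let $\omega(v)=\sqrt{v^2+M^2}$ and $\hat v=v/\omega(v)$. The limiting system is
\begin{equation}\label{VM}
\begin{gathered}
\partial_tf+\hat v\cdot\nabla_xf+(E+\hat v\times B)\cdot\nabla_vf=0,\qquad \rho=\int f\,dv,\qquad j=\int\hat vf\,dv,\\
\partial_tE=\curl B-j,\qquad\partial_tB=-\curl E,\qquad\dv E=\rho,\qquad\dv B=0 .
\end{gathered}
\end{equation}
Its energy is $\mathcal E=\iint\omega f+\frac12\int(E^2+B^2)$. We write $E=E^\perp-\nabla\Phi*\rho$ with $\dv E^\perp=0$.

A \emph{weak solution} is a weakly continuous distributional solution with bounded energy, $0\le f\le(2\pi)^{-3}$ and $\iint f\le1$; compare \cite{DL,Re}. The bound $(2\pi)^{-3}$ is the Pauli principle. A \emph{classical solution} on $[0,t_0]$ is a smooth solution such that $f\ge0$ has compact support, $(E,B)$ is continuous in $L^2$, and all spatial derivatives of $(E,B)$ are bounded.

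\subsection{Notation}

Fix a radial $\chi\in C_c^\infty(\R^3)$ with $0\le\chi\le1$, $\chi=1$ for $|k|\le1$ and $\chi=0$ for $|k|\ge2$. We write $F_{\le K}=\chi(D/K)F$, $F_{>K}=F-F_{\le K}$, $\nabla_\eps=\eps\nabla$ and $\la x\ra=(1+x^2)^{1/2}$. Repeated vector indices are summed.

For a one-particle operator $O$, let $\Gamma(O)=N^{-1}\sum_jO_j$. The fermionic annihilation operator is $\psi(g)$. On antisymmetric vectors, $\|\psi(g)\|\le\|g\|$ and $\|\sum_jO_j\|\le\|O\|_{\mathfrak S^1}$. We put $\cH=H_N/N$ and $P=\mathbf 1(\cH\le\s e)$, where $\s e$ is arbitrary but fixed. Since $\Phi_N$ is positive definite,
\[
\cH\ge\Gamma(T)+\eps^4H_f-C\Lambda/N .
\]
Further, $\dot X=i\eps^{-1}[H_N,X]$, and $X(t)$ is the Heisenberg evolution of $X$.

We realize $\mathcal F$ as the $L^2$ space of the Gaussian vacuum measure, with expectation $\mathbb E_0$. Then $A$ is a smooth, divergence-free random field of polynomial growth, and $\Psi(A)$ denotes the value of a vector $\Psi$ at a field configuration. Constants may depend on $\s e$, $\delta$, $\kappa$, $\mathfrak r$, $M$ and on test functions, but not on $N$. Throughout, $N$ is large and $o(1)$ refers to $N\to\infty$.

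\section{Main results}\label{s:main}

To measure the kinetic momentum we use the averaged potential $A^\circ=A_{\le1/\eps}$. For real $c\in C_c^\infty(\R^3)$ let $O_c$ be the standard quantization of $c(p-A^\circ(x))$, that is,
\[
(O_cu)(x)=\int\check c(-z)\,e^{-iA^\circ(x)\cdot z}u(x+\eps z)\,dz,\qquad\check c(z)=(2\pi)^{-3}\int c(v)e^{ivz}dv .
\]
A \emph{macroscopic observable} is a real linear combination $X$ of the operators
\[
\Gamma(O_c^*\,\theta(x)\,O_c),\qquad\hat E(\xi),\qquad\hat B(\xi),
\]
with real $\theta,c,\xi\in C_c^\infty$ and $\dv\xi=0$. Its classical counterpart $X(f,E,B)$ is the same combination of $\iint\theta(x)c(v)^2f$, $\int\xi\cdot E$ and $\int\xi\cdot B$. Our first result assumes nothing about the state except an energy bound.

\begin{theorem}\label{t:weak}
Let Assumption~\ref{ass} hold, and let $\varrho_N$ be density matrices with $\Tr\varrho_N\mathbf 1(\cH>\s e)\to0$ for some $\s e$. Then every subsequence has a further subsequence for which the following holds. There is a probability measure $\mathbb Q$ on the global weak solutions of \eqref{VM} with mass $M$ and energy at most $\s e$ such that, for every $t\ge0$, every macroscopic observable $X$ and every bounded continuous function $\phi$,
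\[
\Tr\big[\varrho_{N,t}\,\phi(X)\big]\longrightarrow\int\phi\big(X(f_t,E_t,B_t)\big)\,d\mathbb Q .
\]
\end{theorem}

\begin{remark}
The theorem covers three regimes.
\begin{itemize}
\item[a)] For a fixed bare mass $m>0$ and $1\ll\Lambda\ll N^{2/3}$, one has $M=m$. This includes the Compton cutoff $\Lambda\sim N^{1/3}$.
\item[b)] For a fixed bare mass $m>0$ and $\Lambda N^{-2/3}\to\lambda_0>0$, one has $M^2=m^2+c_\kappa\lambda_0^2$. The usual Hamiltonian then leads to a different equation from its formal classical limit. In particular, the range in a) is sharp.
\item[c)] For $N^{2/3}\ll\Lambda\le N^{1-\delta}$, any prescribed physical mass is obtained from the divergent choice $m_N^2=M^2-c_\kappa\Lambda^2N^{-4/3}$.
\end{itemize}
The mass shift is a quantum effect. The classical electromagnetic mass is of order $\Lambda/N$ and vanishes in all three regimes.
\end{remark}

\subsection{Convergence to classical solutions}

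Let $(\bar f,\bar E,\bar B)$ be a classical solution with $\iint\bar f=1$, and let $\bar A_t=\curl(-\Delta)^{-1}\bar B_t$. Let $\alpha_t(k,i)$ be the mode function which, substituted for $\eps^2a_{k,i}$ in the expansions of $\hat E$ and $\hat B$, gives $\bar E^\perp_t$ and $\bar B_t$. We say that $\varrho_{N,t}$ \emph{concentrates} on the solution at time $t$ if
\begin{gather}
\Tr\varrho_{N,t}\Big|\Gamma(\Op\phi)-\iint\phi(x,v+\bar A_t(x))\bar f_t(x,v)\,dx\,dv\Big|^2\to0\quad\text{for all }\phi\in C_c^\infty(\R^6),\label{ca}\\
\Delta_N(t):=\sum_i\int|k|\,\Tr\big[\varrho_{N,t}(\eps^2a_{k,i}-\alpha_t(k,i))^*(\eps^2a_{k,i}-\alpha_t(k,i))\big]dk\to0 .\label{cb}
\end{gather}
Here $\Op$ is the Weyl quantization with parameter $\eps$. Condition \eqref{ca} implies that the Wigner functions of all reduced density matrices converge weakly and factorize. The quantity $\Delta_N$ is the energy of the photons outside the coherent state.

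\begin{theorem}\label{t:strong}
Let Assumption~\ref{ass} hold, and let $(\bar f,\bar E,\bar B)$ be a classical solution of \eqref{VM} with mass $M$ on $[0,t_0]$. Suppose that $\varrho_N$ concentrates on it at time $0$ and that
\begin{equation}\label{cc}
\limsup_{N\to\infty}\Tr\varrho_N\cH\le\mathcal E(\bar f_0,\bar E_0,\bar B_0).
\end{equation}
Then $\varrho_{N,t}$ concentrates on it at every time $t\in[0,t_0]$.
\end{theorem}

\begin{proposition}\label{p:data}
If $\bar f_0\le(2\pi)^{-3}$, then the hypotheses of Theorem~\ref{t:strong} are satisfied by the tensor product of a suitable mixture of Slater determinants with a coherent photon state.
\end{proposition}

\begin{remark}
By \cite[Theorem 1.1]{OAI}, all data with $0\le f_0\in C_c^\infty$ and $E_0,B_0\in C_b^\infty\cap L^2$ that obey the two constraints generate a global smooth solution, with $f$ compactly supported on bounded time intervals. The mass is normalized to one there, which is a rescaling. The field derivatives are bounded, by Kirchhoff's formula outside a compact set. For such data Theorem~\ref{t:strong} therefore holds for all times. We use the preprint \cite{OAI} only for this remark.
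\end{remark}

\begin{remark}
The proof uses compactness and gives no rate, and the convergence of the particles is weak. We do not treat spin, the non-relativistic kinetic energy, or cutoffs $\Lambda\gtrsim N$. A second-order correction to $M^2$, of size $O(\Lambda^2/N^2)$, appears in the proof. We expect it to contribute to the limit when $\Lambda\sim N$.
\end{remark}

\subsection{Comparison with the literature}

The closest work is \cite{Le}, which builds on \cite{LS}. It treats the non-relativistic Hamiltonian in the same scaling, with a fixed cutoff and for states near a semiclassical Slater determinant times a coherent state. It derives the Vlasov--Maxwell system for extended charges, with explicit trace norm estimates. The cutoff is also fixed in the bosonic limit of \cite{LP} and in the derivations of the Newton--Maxwell equations in \cite{AFH,JL}. For classical rigid charges, the Vlasov--Maxwell limit was proved for fixed radius in \cite{Go}, and for radii $N^{-\gamma}$ with $\gamma<1/12$ in \cite{La}. For the Maxwell--Schr\"odinger equations without regularization, \cite{BP} treats monokinetic data and describes the kinetic case as open.

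For the bosonic Nelson model, classical limits with an infinite \emph{energy} renormalization are known \cite{AF,FLLM}. The effective dynamics of one electron with a renormalized dispersion law is derived at fixed cutoff in \cite{BCFFS}. The contribution of vacuum fluctuations to the self-energy was studied by Weisskopf \cite{We}; for rigorous results at large cutoff see \cite{LL,Fu}. We know of no earlier derivation of a kinetic equation from a quantum field model that involves an infinite \emph{mass} renormalization.

Several of our tools have well-known origins. Passing through limit measures and a Liouville equation follows \cite{AN,AL}. Writing a field as a Gaussian part plus a shift of finite energy is the idea of \cite{BG}; here it comes from Talagrand's inequality \cite{Ta}. The correctors of Section~\ref{s:packets} are in the spirit of homogenization \cite{CM} and of the renormalization of the Anderson model \cite{HL}. The gain of regularity that comes from particles being slower than light goes back to \cite{GS,BGP}.

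\section{Proof of the main results}\label{s:proof}

At bounded energy the field is a typical vacuum configuration plus a function with square integrable gradient. On a wave packet of width $\eps$, the rapidly oscillating part of the field acts only through the mean of its square, and this shifts the mass. The remaining high frequencies exert a force of order one. That force averages out in time, because electrons and photons move at different speeds.

\subsection{Proof of Theorem~\ref{t:weak}}

Let $\s p=-i\nabla_z$ on $L^2(\R^3_z)$, and define the unitary operators
\[
(U_xe)(y)=\eps^{-3/2}e^{iA^\circ(x)\cdot(y-x)/\eps}\,e\big((y-x)/\eps\big).
\]
Let $\mathcal C$ be the class of operators $\s c$ on $L^2(\R^3_z)$ whose momentum space kernel $\s c(v,v')$ lies in $C_c^\infty(\R^6)$. By Fourier series, each is a rapidly convergent sum of rank one operators in $\mathcal C$. We put $\s c^\flat(v)=(2\pi)^3\s c(v,v)$ and $\nabla_l\s c=-i[z_l,\s c]$, so that $(\nabla_l\s c)^\flat=\partial_l\s c^\flat$. The local observables are
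\[
n_x[\s c]=\sum_{j=1}^N(U_x\s cU_x^*)_j,\qquad\hat f(\theta,\s c)=\int\theta(x)\,n_x[\s c]\,dx .
\]
The Pauli principle gives $\|n_x[\s c]\|\le\|\s c\|_{\mathfrak S^1}$. Moreover, $\Gamma(O_c^*\theta O_c)=\hat f(\theta,|\check c\ra\la\check c|)$.

We call $\hat f(\theta,\s c)$, $\hat E(\xi)$ and $\hat B(\xi)$ the \emph{generators}. Consider the $C^*$-algebra of bounded operator sequences, indexed by $N$, modulo sequences that tend to zero in norm. Let $\mathfrak A$ be the subalgebra generated by $\mathcal R=(1+\cH)^{-1}$ and by all $X\mathcal R$ with $X$ a generator.

\begin{lemma}\label{l:phase}
The algebra $\mathfrak A$ is commutative, $\mathfrak A=C_0(\Sigma)$. The points of $\Sigma$ are quadruples $(\s h,f,E^\perp,B)$ with
\[
0\le f\le(2\pi)^{-3},\qquad\iint f\le1,\qquad\mathcal E(f,E,B)\le\s h,
\]
and the sets $\Sigma_{\s e}=\{\s h\le\s e\}$ are compact and metrizable. Say that a sequence $X$ has the \emph{symbol} $\s x\in C(\Sigma)$ if $g(\cH)Xg(\cH)$ represents $g(\s h)^2\s x$ for all $g\in C_c^\infty(\R)$. Then $\cH$, $\hat f(\theta,\s c)$, $\hat E(\xi)$, $\hat B(\xi)$ have the symbols $\s h$, $\iint\theta\s c^\flat f$, $\int\xi\cdot E^\perp$, $\int\xi\cdot B$.
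\end{lemma}

For a generator $X$, let $\s v_X$ be the function on $\Sigma$ that \eqref{VM} prescribes for the time derivative of its symbol. For $X=\hat f(\theta,\s c)$ it is
\[
\s v_X=\iint f\,\big(\hat v\cdot\nabla_x+(E+\hat v\times B)\cdot\nabla_v\big)(\theta\s c^\flat).
\]
This function is not continuous on $\Sigma$.

\begin{lemma}\label{l:motion}
For each generator $X$ one has $\limsup_N\|P\dot XP\|<\infty$. There are sequences $X^K$, $K\ge1$, whose symbols converge to $\s v_X$ pointwise and boundedly on each $\Sigma_{\s e}$, such that for all $\s e$ and $t_0$
\[
\lim_{K\to\infty}\limsup_{N\to\infty}\sup_{t\le t_0}\Big\|P\Big(X(t)-X-\int_0^tX^K(s)\,ds\Big)P\Big\|=0 .
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{t:weak}]
We may assume $\varrho_N=P\varrho_NP$, since this changes the states by $o(1)$ in trace norm. Fix $g\in C_c^\infty(\R)$ with $g=1$ on $[0,\s e+1]$, and write $\widetilde X=g(\cH)Xg(\cH)$. Let $X_0=\cH$, and let $X_1,X_2,\dots$ be a dense family of self-adjoint generators. Their symbols embed $\Sigma_{\s e}$ into $\R^\infty$. The operators $\widetilde X_i(t)$ are bounded and Lipschitz in $t$, uniformly in $N$. By the Arzel\`a--Ascoli theorem, along a subsequence, $\varrho_{N,t}$ converges on $\mathfrak A$ to a weakly continuous family of probability measures $\nu_t$ on $\Sigma_{\s e}$.

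Differentiate a product $\widetilde X_{i_1}(t)\cdots\widetilde X_{i_n}(t)$. In each of the $n$ terms, replace the differentiated factor by $\widetilde X^K_i(t)$. After an integration by parts in time, the error in the integrated identity is bounded by a constant times the supremum in Lemma~\ref{l:motion}. We let $N\to\infty$, and then $K\to\infty$ by dominated convergence. This gives
\[
\int\Pi\,d\nu_t-\int\Pi\,d\nu_0=\int_0^t\!\!\int\sum_i\s v_{X_i}\,\partial_i\Pi\;d\nu_s\,ds,\qquad\s v_{X_0}=0,
\]
for polynomials $\Pi$ in finitely many coordinates, and hence for smooth cylindrical functions.

We now use the superposition principle \cite[Theorem 7.1]{AT}. It states that a weakly continuous family of probability measures on $\R^\infty$, which solves this equation for a Borel vector field with integrable components, is the family of time marginals of a probability measure on the integral curves. We apply it on consecutive unit intervals and concatenate, obtaining a measure $\mathbb Q$. Almost every curve stays in the closed set $\Sigma_{\s e}$ and has constant $\s h$. It solves the Vlasov equation and the transverse Maxwell equations.

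The bounds on $f$ give $\|\int_{R\le|v|\le2R}f\,dv\|_{L^2}=o(R)$. Testing with $\chi(v/R)$ therefore yields $\partial_t\rho+\dv j=0$. This gives conservation of mass and the longitudinal Maxwell equation, so the curves are weak solutions.

Finally, let $X$ be a macroscopic observable. Let $g_1\in C_c^\infty$ equal one on $[0,\s e]$, with $g=1$ on its support. Commutativity of $\mathfrak A$ gives $\|(X-\widetilde X)g_1(\cH)\|\to0$ and $\|[\widetilde X,g_1(\cH)]\|\to0$. Hence $\|((X-z)^{-1}-(\widetilde X-z)^{-1})P\|\to0$ for $z\notin\R$. So $X$ and $\widetilde X$ have the same limiting distribution, namely that of the symbol under $\nu_t$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:strong}}

\begin{lemma}\label{l:ws}
A weak solution with $\mathcal E(t)\le\mathcal E(0)$ for all $t$ coincides with a classical solution that has the same initial data, as long as the latter exists.
\end{lemma}

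\begin{proof}[Proof of Theorem~\ref{t:strong}]
We first show that, given \eqref{cb}, condition \eqref{ca} is equivalent to
\begin{equation}\label{ca2}
\Tr\varrho_{N,t}\Big|\hat f(\theta,\s c)-\iint\theta\s c^\flat\bar f_t\Big|^2\to0\qquad\text{for all }\theta,\s c .
\end{equation}
By Hardy's inequality and the commutation relations, $\int_{\s B}\Tr\varrho_{N,t}|A^\circ(x)-\bar A_t(x)|^2dx\le C\Delta_N(t)+o(1)$ for every ball $\s B$. Since $n_x[\s c]$ is a Lipschitz function of $A^\circ(x)$, we may replace $A^\circ$ by $\bar A_t$. Then $\hat f(\theta,\s c)=\Gamma(O)$, where the Weyl symbol of $O$ is $\theta(x)\s c^\flat(p-\bar A_t(x))+O(\eps)$, with all derivatives. Such symbols span a dense subspace of $C_c^\infty(\R^6)$. The equivalence follows from the Calder\'on--Vaillancourt theorem.

Let $\mathcal E_0$ be the right side of \eqref{cc}, and let $\nu$ be a limit point of $\varrho_N$ on $\mathfrak A$. By \eqref{cc}, $\nu$ is a probability measure with $\int\s h\,d\nu\le\mathcal E_0$. By \eqref{cb} and \eqref{ca2}, $(f,E,B)$ equals the initial datum $\nu$-almost surely. Lemma~\ref{l:phase} then forces $\s h=\mathcal E_0$ almost surely. Thus $\cH\to\mathcal E_0$ in probability and, by \eqref{cc}, in the mean.

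Theorem~\ref{t:weak} therefore applies, and $\mathbb Q$-almost every solution has $\mathcal E(t)\le\s h=\mathcal E(0)$. By Lemma~\ref{l:ws}, it is the classical solution on $[0,t_0]$. This gives \eqref{ca2} at time $t$, along the full sequence.

Step 5 in the proof of Lemma~\ref{l:phase} shows that the kinetic and Coulomb energies are each lower semicontinuous in the limit. Since the total energy is conserved for both dynamics,
\[
\limsup_N\eps^4\Tr\varrho_{N,t}H_f\le\tfrac12\|\bar E_t^\perp\|^2+\tfrac12\|\bar B_t\|^2 .
\]
The expectations of the fields converge weakly in $L^2$. Expanding the square in $\Delta_N(t)$ gives \eqref{cb}, and \eqref{ca} follows.
\end{proof}

\section{Properties of the quantized field}\label{s:field}

We may assume $\delta\le1/3$. We put $\ell=N^{-\delta}$, $\tau=\delta/100$ and $r=100/\tau$, so that
\[
\eps\le\ell,\qquad\eps\Lambda\le\ell\eps^{-2},\qquad\eps\sigma_N\le C\ell .
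\]
Let $\|\cdot\|_{(q)}$ be the norm of $L^q(\la x\ra^{-4}dx)$. For a function $F$, let $F^1=F_{\le1/\eps}$ and $F^\lambda=F_{\le\lambda/\eps}-F_{\le\lambda/(2\eps)}$ for $\lambda=2,4,8,\dots$

\subsection{Vacuum fluctuations}

For a divergence-free field $G$ with frequencies in $|k|\le\Lambda$, define
\[
Z=G_{>2/\eps},\qquad Y=Z^2-\sigma_N^2,\qquad V=(1+p^2)^{-1}Y,\qquad Y'=YV-c_N .
\]
Here $c_N$ is the vacuum expectation of $Y(x)V(x)$ for $G=A$. We measure the size of $G$ by
\[
\s n(G)=\|G_{\le2/\eps}\|_{(r)}+\|\nabla G_{\le2/\eps}\|_{(r)}+\sum_\lambda\lambda^{-\tau}\Big(\frac{\|Z^\lambda\|_{(r)}}{\eps\lambda}+\frac{\|Y^\lambda\|_{(r)}}{\eps\ell^{1/2}\lambda^{3/2}}+\frac{\|Y'^\lambda\|_{(r)}}{\eps\ell\lambda}\Big).
\]
Only terms with $\lambda\le C\ell\eps^{-2}$ are nonzero.

\begin{lemma}\label{l:vac}
One has $\mathbb E_0\,\s n(A)^2\le C$ and $|c_N|\le C\ell^2$.
\end{lemma}

\begin{proof}
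All moments are equivalent on polynomials of degree at most four in a Gaussian field, so it suffices to bound second moments at a point. In the variable $q=\eps k$, the spectral density of $A$ is at most $S(q)=C\eps^2|q|^{-1}\mathbf 1(|q|\le\eps\Lambda)$. This bounds the first two terms and gives $\mathbb E_0|Z^\lambda|^2\le C\eps^2\lambda^2$.

By Wick's theorem, $Y$ is a constant $O(\eps^2)$ plus a second chaos with spectral density at most $C\,S*S\le C\eps^5\Lambda\le C\eps^2\ell$. Hence $\mathbb E_0|Y^\lambda|^2\le C\eps^2\ell\lambda^3$. The density of the second chaos in $V$ is at most $C\eps^2\ell\la q\ra^{-4}$, and $|c_N|\le C\eps^2\ell\cdot\eps\Lambda+C\eps^4\le C\ell^2$.

The fourth chaos in $YV$ has density at most a constant times the convolution of these two densities, which is $O(\eps^4\ell^2)$. The kernel of the second chaos in $YV$ is dominated by that of $Y$ times
\[
C\eps^2+C\sup_{q'}\int S(q)\la q-q'\ra^{-2}dq\le C\eps^2\log N,
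\]
so its density is $O(\eps^4\ell^2)$ as well. Therefore $\mathbb E_0|Y'^\lambda|^2\le C\eps^4\ell^2\lambda^3\le C\eps^2\ell^2\lambda^2$.
\end{proof}

Call $h\in L^6$ admissible if it is divergence-free, has frequencies in $|k|\le\Lambda$, and $\nabla h\in L^2$. We say that $A$ is \emph{good} if
\[
A=G+h,\qquad h\text{ admissible},\qquad\s n(G)+\|\nabla h\|_2\le C_0 .
\]

\begin{lemma}\label{l:good}
There are a constant $C_0=C_0(\s e)$ and a function $0\le\vartheta(A)\le1$ such that $A$ is good whenever $\vartheta(A)<1$, and $\|(1+\cH)^{1/2}\vartheta P\|\le CN^{-30}$.
\end{lemma}

\begin{proof}
Let $\mathcal U(A)=\inf_h\{\s n(A-h)^2+\|\nabla h\|_2^2\}$. By continuity the infimum may be taken over a countable set, so $\mathcal U$ and a nearly optimal $h$ are measurable. We claim that
\begin{equation}\label{U}
\mathcal U\le C+4\eps^4H_f .
\end{equation}
Choose a real orthonormal basis $(e_i)$ of divergence-free fields such that $e_i$ has frequencies in a dyadic shell $\omega_i\le|k|<2\omega_i$. Then $\hat A=\eps^2\sum_ig_i(2|D|)^{-1/2}e_i$, where the $g_i$ are independent standard Gaussians in the vacuum. For a unit vector $\Psi$,
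\[
\la\Psi,H_f\Psi\ra\ge\sum_i\omega_i\,\mathbb E_0\|\partial_{g_i}\Psi\|^2 .
\]
The inequalities of Talagrand \cite{Ta} and Gross \cite{Gr} give the following. If $\gamma$ is the standard Gaussian measure on $\R$ and $\varphi^2\gamma$ is a probability measure, then the monotone map from $\varphi^2\gamma$ to $\gamma$ has quadratic cost at most $4\int|\varphi'|^2d\gamma$.

Let $g$ have density $\|\Psi\|^2$ with respect to the vacuum measure. Define $g_i'$ by applying this map to the conditional law of $g_i$ given $g_1,\dots,g_{i-1}$. The $g_i'$ are independent standard Gaussians. Fisher information decreases under taking marginals, so $\mathbb E|g_i-g_i'|^2\le4\,\mathbb E_0\|\partial_{g_i}\Psi\|^2$. Thus $h=A(g)-A(g')$ satisfies
\[
\mathbb E\|\nabla h\|_2^2\le\eps^4\sum_i\omega_i\,\mathbb E|g_i-g_i'|^2\le4\eps^4\la\Psi,H_f\Psi\ra .
\]
Together with Lemma~\ref{l:vac}, this proves \eqref{U}.

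Replacing $\hat A$ by $\hat A+\xi$ changes $\mathcal U^{1/2}$ by at most $\Lambda\|\xi\|_2$. Let $\vartheta_n=\vartheta_*(\mathcal U^{1/2}-L-n)$, where $\vartheta_*$ increases smoothly from $0$ to $1$ on $[0,1]$. By \eqref{U}, for $L$ large, $\cH\ge\s e+1$ on vectors supported in $\{\mathcal U\ge L^2\}$. The function $\vartheta_n$ commutes with all terms of $\cH$ except $\eps^4H_f$, which is a Dirichlet form, and $\vartheta_{n-1}=1$ where $\vartheta_n$ varies. With $s_n=\|\vartheta_nP\|$, the IMS formula gives for unit vectors $\Psi=P\Psi$
\[
(\s e+1)\|\vartheta_n\Psi\|^2\le\la\vartheta_n\Psi,\cH\vartheta_n\Psi\ra\le\mathrm{Re}\la\vartheta_n\Psi,\vartheta_n\cH\Psi\ra+C\eps^8\Lambda^2s_{n-1}^2\le\s e\,s_n^2+C\eps^2s_{n-1}^2 .
\]
Hence $s_n\le C\eps s_{n-1}$, and $\vartheta=\vartheta_{90}$ has the required properties.
\end{proof}

For a good field we write
\[
b=A-Z=h+G_{\le2/\eps},\qquad\pi_b=p-b,\qquad X^\lambda=(1+p^2)^{-1}Z^\lambda,\qquad V'=(1+p^2)^{-1}Y' .
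\]
We also put $\Xi=\nabla_\eps\times(p^2)^{-1}Z$, so that $Z=\nabla_\eps\times\Xi$. Note that $A^\circ=b_{\le1/\eps}$ and $\|b\|_{(6)}+\|\nabla b\|_{(2)}\le C$. The definition of $\s n$ gives
\begin{equation}\label{Lr}
\lambda\|X^\lambda\|_{(r)}+\|\nabla_\eps X^\lambda\|_{(r)}\le C\eps\lambda^\tau,\qquad
\lambda\|V^\lambda\|_{(r)}+\|\nabla_\eps V^\lambda\|_{(r)}\le C\eps\ell^{1/2}\lambda^{1/2+\tau}.
\end{equation}
Let $R_N=N^{20}$ and $\varpi=\la x/R_N\ra$. Bernstein's inequality gives $|F|\le CN^\tau\varpi\|F\|_{(r)}$ for functions with frequencies in $|k|\le CN$. Summing over $\lambda$, we obtain
\begin{equation}\label{sup}
\begin{gathered}
|\Xi|+|\nabla_\eps G_{\le2/\eps}|+\sum_\lambda\big(|X^\lambda|+|\nabla_\eps X^\lambda|\big)\le C\eps\ell^{-1/8}\varpi,\qquad|Z|\le CN\varpi,\\
|V|+|\nabla_\eps V|\le C\ell^{7/8}\varpi,\qquad|V'|+|\nabla_\eps V'|\le C\eps\ell^{7/8}\varpi .
\end{gathered}
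\end{equation}

\subsection{The kinetic energy in a good field}

Let $\cD(O)=\int_0^\infty e^{-sT}Oe^{-sT}ds$, which solves $T\cD(O)+\cD(O)T=O$. If $O$ is symmetric and $\|Ou\|\le c\|Tu\|$, then $\pm O\le cT$ by operator monotonicity, and so
\begin{equation}\label{D}
\|\cD(O)\|\le c/2 .
\end{equation}
For divergence-free $\xi$, let $\partial_\xi$ be the derivative with respect to $A$ in the direction $\xi$. The current is
\[
J(\xi)=-\partial_\xi T=\cD\big(2\xi\cdot\pi-\partial_\xi\Theta(Q)\big).
\]

Since $Q\ge-CN^{2/3}$, we may cut off $\Theta$ so that it is supported in $[-CN^{2/3},s_0]$ and $|\Theta^{(n)}(s)|\le C_n\la s\ra^{1-n}$. In the Helffer--Sj\"ostrand formula for $\Theta(Q)$ one has $\|\pi(Q-z)^{-1}\|\le CN^{1/3}|\mathrm{Im}\,z|^{-1}$, and the almost analytic extension satisfies $\int|\bar\partial\widetilde\Theta||\mathrm{Im}\,z|^{-2}\le C\log N$. Therefore, for every $A$, good or not,
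\begin{equation}\label{crude}
\|\pi u\|\le C(1+\sigma_N)\|Tu\|,\qquad\|J(\xi)\|\le CN^{1/2}\|\xi\|_\infty .
\end{equation}

\begin{lemma}\label{l:T}
Let $A$ be good and $\theta\in C_c^\infty$. Then $\|\Theta(Q)\la x\ra^{-1}\|\le N^{-15}$, $\|[T,\theta]\|\le C\ell$, and
\begin{equation}\label{equiv}
\|\la x\ra^{-2}\pi_bu\|\le C\|Tu\|,\qquad\|Tu\|\le C\big\|\la x\ra(|\pi_bu|+|u|)\big\| .
\end{equation}
With $J_b(\xi)=\cD(2\xi\cdot\pi_b)$ and $\|u\|_T=\|T^{1/2}u\|$,
\begin{equation}\label{J}
\begin{aligned}
|\la u,J_b(\xi)u\ra|&\le C\|\la x\ra^3\xi\|_\infty\|u\|_T^2,\\
|\la u,(J-J_b)(\xi)u\ra|&\le C\ell^{1/2}\big\|\la x\ra^3(|\xi|+|\nabla_\eps\xi|)\big\|_\infty\|u\|_T^2 .
\end{aligned}
\end{equation}
The bounds \eqref{J} also hold if $\xi(x)$ takes values in the bounded operators on the other particles.
\end{lemma}

\begin{proof}
We have $Q=\pi_b^2+M_N^2+W$ with $W=Y-2Z\cdot\pi_b$. Integration by parts gives
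\[
\la u,Wu\ra=\int V|u|^2+\nabla_\eps V\cdot\nabla_\eps|u|^2-2\,\Xi\cdot\nabla_\eps\times(\bar u\,\pi_bu),
\]
and $|\nabla_\eps\times(\bar u\,\pi_bu)|\le C|\pi_bu|^2+C|\nabla_\eps b||u|^2$. By the diamagnetic and Sobolev inequalities, $\int|\nabla_\eps h||u|^2\le C\eps^{-1/2}(\|\pi_bu\|^2+\|u\|^2)$. Hence \eqref{sup} yields
\begin{equation}\label{form}
|\la u,Wu\ra|\le C\ell^{3/8}\big\|\varpi(|\pi_bu|+|u|)\big\|^2 .
\end{equation}

Let $\chi_1=\chi(x/R_N)$. Let $\chi_2^2+\chi_3^2=1$ be a smooth partition at scale $R_N$, with $\chi_2=1$ for $|x|\le2R_N$ and $\chi_2=0$ for $|x|\ge4R_N$. By the IMS formula and \eqref{form},
\[
Q':=Q+\sigma_N^2\chi_3^2\ge\chi_2Q\chi_2+M_N^2\chi_3^2-o(1)\ge M^2-o(1),
\]
so $\Theta(Q')=0$. Now $Q\chi_1-\chi_1Q'=[\pi^2,\chi_1]$ carries a factor $R_N^{-1}$. The Helffer--Sj\"ostrand formula therefore gives $\|\Theta(Q)\chi_1\|\le CN^{-19}$. Since $\|\Theta(Q)\|\le CN^{2/3}$, the first claim follows.

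The second claim follows from $[T,\theta]=\cD([\pi^2,\theta]+[\Theta(Q),\theta])$, using \eqref{D}, \eqref{crude} and $\eps\sigma_N\le C\ell$. The same argument applies to $\chi_1$. By \eqref{form} and $\Theta\ge0$ we get $\|\pi_b\chi_1u\|\le C\|T\chi_1u\|\le C\|Tu\|$. For $|x|\ge R_N$ we use $\pi_b=\pi+Z$, \eqref{crude} and \eqref{sup}. This proves the first inequality in \eqref{equiv}. The second follows from \eqref{form} and the bound on $\Theta(Q)$.

The first line of \eqref{J} follows from \eqref{equiv} and $\int_0^\infty\|Te^{-sT}u\|\|e^{-sT}u\|\,ds\le C\|u\|_T^2$. For the second line, $J-J_b=-\cD(2\xi\cdot Z+\partial_\xi\Theta(Q))$. We write
\[
\xi\cdot Z=i[\pi_{b,l},(\Xi\times\xi)_l]+\Xi\cdot\nabla_\eps\times\xi
\]
and argue in the same way, using \eqref{sup}. Finally, write $\Theta=\Theta\Theta_1$, where $\Theta_1$ is supported below $M^2$ and obeys the same bounds as $\Theta$. Apply the product rule and the Helffer--Sj\"ostrand formula. In each term $\xi$ stands next to $\Theta(Q)$ or $\Theta_1(Q)$, because $\xi\cdot\pi=\pi\cdot\xi$. Thus $\|\partial_\xi\Theta(Q)\|\le N^{-10}\|\la x\ra\xi\|_\infty$.
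\end{proof}

\subsection{Wave packets and the renormalized mass}\label{s:packets}

Fix a ball $\s B$, a point $x\in\s B$ and a dyadic number $\mu\ge4$. Let
\begin{gather*}
\s T_x=U_x^*TU_x,\qquad\omega_N=(\s p^2+M_N^2-c_N)^{1/2},\qquad\s A^{(\mu)}(z)=A_{\le\mu/\eps}(x+\eps z)-A^\circ(x),\\
\s L_x=-\frac1\eps\int_0^\infty e^{-s\omega_N}\big(\s A^{(\mu)}\cdot\s p+\s p\cdot\s A^{(\mu)}\big)e^{-s\omega_N}ds .
\end{gather*}
For good $A$, put $\s b(z)=b(x+\eps z)-A^\circ(x)$ and $\s Z(z)=Z(x+\eps z)$. Rescale $Y$, $Y'$, $V$, $V'$, $X^\lambda$, $\Xi$ and $h_>=h_{>\mu/\eps}$ in the same way as $Z$. With $X=\sum_{\lambda>\mu}X^\lambda$, the corrector is
\[
\cV g=\s Vg-2\s X\cdot\s pg .
\]
Below, $\|g\|_{\mathcal S}$ denotes a Schwartz seminorm of sufficiently high order.

\begin{lemma}\label{l:packet}
Let $A$ be good. There is a function $d$ with $\|d\|_{L^{4/3}(\s B)}\le C\ell^{7/8}$ such that, for all Schwartz functions $e$,
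\begin{equation}\label{p1}
\|(\s T_x-\omega_N)e\|\le d(x)\|e\|_{\mathcal S},\qquad\|(F(\s T_x)-F(\omega_N))e\|\le C\min\{1,d(x)\}\|e\|_{\mathcal S}.
\end{equation}
Here $F\in C_c^\infty$, or $F(t)=e^{-st}$ with $C$ independent of $s\ge0$. Moreover,
\begin{equation}\label{p2}
(\s T_x-\omega_N)e=\eps\s L_xe+\s T_x\cV e+\eps r_x,\qquad\big\|\,\|r_x\|\,\big\|_{L^{4/3}(\s B)}\le(C\mu^{-1/2}+C_\mu\ell^{1/4})\|e\|_{\mathcal S}.
\end{equation}
\end{lemma}

\begin{proof}
Define the local averages $[F]_q(x)=(\int|F(x+\eps z)|^q\la z\ra^{-4}dz)^{1/q}$. By Jensen's inequality, $\|[F]_q\|_{L^{q'}(\s B)}\le C\|F\|_{(q')}$ for $q'\ge q$. Let $\eta=\eps[\nabla b]_2$. Then $\|\eta\|_{L^2(\s B)}\le C\eps$ and $\|\eta\|_{L^\infty(\s B)}\le C\eps^{-1/2}$, so
\begin{equation}\label{eta}
\|\eta\|_{L^q(\s B)}\le C\eps^{3/q-1/2},\qquad2\le q\le\infty .
\end{equation}
Since $A^\circ(x)$ is an average of $b$, the Poincar\'e and Sobolev inequalities bound the $H^1$ and $L^6$ norms of $\la z\ra^{-n}\s b$ by $C\eta$, for large $n$. Likewise, all derivatives of $\s A^{(\mu)}$ are bounded by $C_\mu\la z\ra^n\eta'$, where $\eta'=\eps[\nabla A_{\le\mu/\eps}]_2$ and $\|\eta'\|_{L^2(\s B)}\le C_\mu\eps$.

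\emph{Step 1: the square of $\s T_x$.} With $\Theta$ standing for $U_x^*\Theta(Q)U_x$,
\[
\s T_x^2=\s p^2+M_N^2-2(\s b+\s Z)\cdot\s p+\s b^2+2\s Z\cdot\s b+\s Y+\Theta,\qquad\s b+\s Z=\s A^{(\mu)}+\s h_>+(1+\s p^2)\s X .
\]
Let $\|g\|_{\mathcal S}=1$ and $u=\cV g$. Inserting $\s Y\s V=c_N+\s Y'$, we find
\begin{equation}\label{id}
(\s T_x^2-\omega_N^2)g=-2\s A^{(\mu)}\cdot\s pg+\s T_x^2u+\s r,
\end{equation}
where the constant $c_N$ has cancelled and
\begin{align*}
\s r={}&(\s b^2-2\s h_>\cdot\s p)g+2\s Z\cdot\s b\,g-\big\{\s r'+(M_N^2-1-2\s p\cdot\s b+\s b^2)u\big\}\\
&+\big\{2\s Z\cdot(\s p-\s b)u-\s Y'g+2\s Y\s X\cdot\s pg\big\}+\Theta(g-u).
\end{align*}
Here $\s r'$ is the sum of the terms $2\s p\cdot(F\s pg')-F\s p^2g'$ with $(F,g')=(\s V,g)$ and $(\s X_l,-2\s p_lg)$. By \eqref{equiv},
\[
\|\s T_x^{-1}(r_0+\s p\cdot r_1)\|\le C\|r_0\|+C\|\la z\ra^2(1+|\s b|)r_1\| .
\]
To bring $\s r$ into this form, we use
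\[
\s Z\cdot F=\dv(\Xi\times F)+\Xi\cdot\curl F,\qquad\s Y=\s V-\dv\nabla\s V,\qquad\s Y'=\s V'-\dv\nabla\s V',
\]
together with $\curl\s pu=0$. We bound the differentiated potentials by \eqref{sup}. The five groups in $\s r$ then contribute to $\|\s T_x^{-1}\s r\|$, in this order, at most a constant times
\[
\eta^2+[h_>]_2,\qquad\eps\ell^{-1/8}\eta(1+\eta),\qquad(1+\eta)^2\big[|V|+|X|\big]_6,\qquad\eps\ell^{3/4}(1+\eta)^2,\qquad N^{-15}.
\]
The third expression also bounds $\|u\|$. By \eqref{Lr}, \eqref{eta} and $\|h_>\|_2\le C\eps/\mu$, the sum $\Upsilon(x)$ of these expressions satisfies
\[
\|\Upsilon\|_{L^{4/3}(\s B)}\le C\eps(\mu^{-1/2}+\ell^{1/4}).
\]

\emph{Step 2: taking the square root.} Let $e_s=e^{-s\omega_N}e$. Its Schwartz seminorms, and those of its $s$-derivatives, decay exponentially. Differentiating $e^{-s\s T_x}(\s T_x-\omega_N)e_s$ gives
\[
(\s T_x-\omega_N)e=\int_0^\infty e^{-s\s T_x}(\s T_x^2-\omega_N^2)e_s\,ds .
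\]
We insert \eqref{id} and use the identity
\[
\int_0^\infty e^{-s\s T_x}g_s\,ds=\s T_x^{-1}g_0+\int_0^\infty e^{-s\s T_x}\s T_x^{-1}\partial_sg_s\,ds
\]
once on $\s r$ and twice on $\s T_x^2\cV e_s$. This yields
\begin{equation}\label{p3}
(\s T_x-\omega_N)e=-2\int_0^\infty e^{-s\s T_x}\s A^{(\mu)}\cdot\s pe_s\,ds+\s T_x\cV e+O\big(\Upsilon(x)\|e\|_{\mathcal S}\big).
\end{equation}
By \eqref{equiv} and \eqref{sup}, $\|\s T_x\cV e\|\le C\ell^{7/8}(1+\eta)\|e\|_{\mathcal S}$. Taking $\mu=4$ proves the first bound in \eqref{p1}. The second follows from Duhamel's formula, applied to $e^{-s\s T_x}$ or to $e^{is\s T_x}$.

We may now replace $e^{-s\s T_x}$ by $e^{-s\omega_N}$ in \eqref{p3}. The error is at most $C_\mu\eta'\min\{1,d\}$. Since $\|\min\{1,d\}\|_{L^4(\s B)}\le C\ell^{1/4}$, this proves \eqref{p2}.
\end{proof}

\section{Many-body estimates}\label{s:many}

\subsection{Preliminary estimates}

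In this section $\Psi=P\Psi$ is a unit vector and $\la X\ra=\la\Psi,X\Psi\ra$. A bound on all such expectations bounds $\|PXP\|$.

The field $\hat\alpha=|D|\hat A-i\hat E$ contains only annihilation operators. It satisfies $i[H_f,\hat\alpha]=-i|D|\hat\alpha$ and $\int\|\hat\alpha(x)\Psi\|^2dx=2\eps^4\la H_f\ra$. Every component of $\hat E$ and $\nabla\hat A$ is a sum of a term $\s m_0(D)\hat\alpha_l$ and its adjoint, with $\s m_0$ smooth and homogeneous of degree zero. By the commutation relations,
\begin{equation}\label{loc}
\int_{\s B}\big\|(\hat E,\nabla\hat A)_{\le\mu/\eps}(x+y)\Psi\big\|^2dx\le C_\mu\qquad\text{uniformly in }y .
\end{equation}
For arbitrary vectors $\Psi'$, Hardy's inequality gives
\begin{equation}\label{crude2}
\int_{\s B}\big\|(\|\s T_xe\|+\|\s L_xe\|)\Psi'\big\|^2dx\le C_\mu N^{2/3}\la\Psi',(1+\cH)\Psi'\ra .
\end{equation}
Lemma~\ref{l:good}, \eqref{crude} and \eqref{crude2} show that $\vartheta\Psi$ is negligible in all estimates involving $T$ or $J$. We replace $\Psi$ by $(1-\vartheta)\Psi$ in such estimates without further comment.

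Differentiating $U_x$ gives
\begin{equation}\label{grad}
\frac{\partial n_x[\s c]}{\partial A_l^\circ(x)}=-n_x[\nabla_l\s c],\qquad
\frac i\eps\,n_x\big[[\s p_j,\s c]\big]=-\partial_jn_x[\s c]-\partial_jA_l^\circ(x)\,n_x[\nabla_l\s c].
\end{equation}
Let $E^\circ=-i[H_f,A^\circ]$. Since $[E^\circ(x),A^\circ(x)]=O(\eps)$,
\begin{equation}\label{Hf}
i[H_f,n_x[\s c]]=E_l^\circ(x)\,n_x[\nabla_l\s c]+O(\eps).
\end{equation}
The Coulomb potential satisfies $|\nabla^n\Phi_N|\le C_n|y|^{-1-n}$. For $\s c_y=i\eps^{-1}[\Phi_N(y+\eps z),\s c]$, we reduce to rank one operators and distinguish $|\eps z|\le|y|/2$ from $|\eps z|>|y|/2$. This gives
\begin{equation}\label{coul}
\|\s c_y\|_{\mathfrak S^1}\le C|y|^{-2},\qquad\|\s c_y+\partial_l\Phi_N(y)\nabla_l\s c\|_{\mathfrak S^1}\le C\eps|y|^{-3}.
\end{equation}
Finally, the field equations are
\begin{equation}\label{maxwell}
\dot{\hat B}(\xi)=-\hat E(\curl\xi),\qquad\dot{\hat E}(\xi)=\hat B(\curl\xi)-\Gamma\big(J(\kappa(D/\Lambda)\xi)\big).
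\end{equation}

For a family $\Psi'_x$ of $(N-1)$-particle vectors, let $\tn{\Psi'}^2=\mathbb E_0\big(\int_{\s B}\|\Psi_x'(A)\|^4dx\big)^{1/2}$.

\begin{lemma}\label{l:flux}
For every Schwartz function $e$,
\[
\Big|\int_{\s B}\Big\la\psi\big(U_x\big(\eps^{-1}(\s T_x-\omega_N)-\s L_x\big)e\big)\Psi,\Psi_x'\Big\ra dx\Big|\le(C\mu^{-1/4}+C_\mu\ell^{1/4})\,\tn{\Psi'} .
\]
If $\s L_x$ is omitted, the left side is at most $C\tn{\Psi'}$.
\end{lemma}

\begin{proof}
Fix a good $A$ and insert \eqref{p2}. The term $r_x$ is bounded by H\"older's inequality and $\|\psi(g)\|\le\|g\|$. The same applies to $\s L_xe$, whose norm is bounded in $L^2(\s B)$ when $\mu=4$.

The corrector $\cV e$ is a sum of terms $g_x=\s V^\lambda e$, $\lambda\ge1$, and $g_x=-2\s X^\lambda\cdot\s pe$, $\lambda>\mu$. For one of them let $\Psi''=\sqrt N\int_{\s B}U_xg_x\otimes\Psi_x'\,dx$. Then
\[
\Big|\int_{\s B}\la\psi(TU_xg_x)\Psi,\Psi_x'\ra dx\Big|=|\la T_1\Psi,\Psi''\ra|\le\|T_1^{1/2}\Psi\|\,\|\Psi''\|^{1/2}\|T_1\Psi''\|^{1/2}.
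\]
The Cauchy--Schwarz inequality in $x$, with weight $\la(x_1-x)/\eps\ra^{-4}$, and $N\eps^3=1$ give
\[
\|\la x_1\ra\Psi''\|^2\le C\int_{\s B}\|\la z\ra^3g_x\|^2\|\Psi_x'\|^2dx .
\]
The same bound holds for $\pi_b\Psi''$, with $g_x$ replaced by $(\s p-\s b)g_x$. By \eqref{equiv}, \eqref{Lr} and \eqref{eta}, $\|\Psi''\|^{1/2}\|T_1\Psi''\|^{1/2}$ is at most $\|\Psi'(A)\|_{L^4(\s B)}$ times $C\eps\ell^{1/2}\lambda^\tau$ in the first case, and times $C\eps\lambda^{-1/2+\tau}$ in the second. We sum over $\lambda$, integrate over $A$, and use $\la T_1\ra\le C$.
\end{proof}

\subsection{Proof of Lemma~\ref{l:phase}}

\emph{Step 1: commutativity.} By Schur's test, $\hat f(\theta,\s c)=\Gamma(O)$ with $\|O\|\le C$. So two such operators commute up to $O(N^{-1})$. All other commutators of generators are $O(\eps^4)$. By \eqref{crude}, \eqref{crude2} and \eqref{Hf}--\eqref{maxwell}, each generator satisfies $\|\mathcal R^{1/2}[\cH,X]\mathcal R^{1/2}\|\to0$. Hence $[\mathcal R,X]\to0$, and $\mathfrak A$ is commutative. It is separable.

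Since $\mathcal RX^*X\mathcal R\le C\mathcal R$, no character vanishes on $\mathcal R$. A character is therefore determined by the values it assigns to $\cH$ and to the generators, and $\Sigma_{\s e}$ is compact. Symbols respect operator inequalities that hold up to $o(1)$. They are also stable under approximation in the seminorms $\limsup_N\|P\cdot P\|$.

\emph{Step 2: the functions $f$, $E^\perp$, $B$.} The symbols of $\hat E(\xi)$ and $\hat B(\xi)$ are bounded by $C\|\xi\|_2$ on $\Sigma_{\s e}$. This defines $E^\perp,B\in L^2$, and it extends the symbols to all $\xi\in H^1$. If $\s c^\flat=0$, then $\s c=[\s p_j,\s c_j]$ with $\s c_j\in\mathcal C$, and \eqref{grad} and \eqref{loc} give $\|P\hat f(\theta,\s c)P\|\le C\eps$. So the symbol of $\hat f(\theta,\s c)$ is $\iint\theta\s c^\flat f$ for a distribution $f$. From $0\le n_x[|\check c\ra\la\check c|]\le(2\pi)^{-3}\int c^2$ we get $0\le f\le(2\pi)^{-3}$.

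\emph{Step 3: $\Gamma(\theta)$ has the symbol $\int\theta\rho$ for $\theta\in C_0(\R^3)$.} It suffices to treat $0\le\theta\in C_c^\infty(\s B)$. Choose an even $c\in C_c^\infty$ with $c(0)=1$ and $\check c\ge0$. Let $c_R=c(\cdot/R)$, $e_R=\check c_R$ and $O_R=O_{c_R}$. Then $\|O_R\|\le1$ and, by Jensen's inequality, $O_R^*\theta O_R\le\theta+C\eps$. Fatou's lemma gives $\iint f\le1$.

Let $\Psi'=\mathbf 1(T_1\le L)\Psi$, so that $\|\Psi-\Psi'\|\le CL^{-1/2}$. For good $A$, \eqref{equiv} gives $\|\la x_1\ra^{-2}\pi_b\Psi'(A)\|\le CL\|\Psi(A)\|$. The Lieb--Thirring inequality $\int\rho_\gamma^{5/3}\le C\Tr(-i\nabla-b')^2\gamma$ holds for $0\le\gamma\le1$, with $C$ independent of the vector potential $b'$ \cite{LSe}. It bounds the density of $x_1$ in $\Psi'(A)$ in a weighted $L^{5/3}$ space. Since $b$ and $A^\circ$ are bounded in weighted $L^5$ spaces, Taylor's formula gives
\[
\big\|\Psi'(x_1)-e^{-iA^\circ(x_1)\cdot z}\Psi'(x_1+\eps z)\big\|_{L^2(x_1\in\s B)}\le C_L|z|\la z\ra^n .
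\]
Integrating against $e_R(z)$ yields $\|\mathbf 1_{\s B}(1-O_R)\Psi'\|\le C_L/R$. Hence $\la(\theta-O_R^*\theta O_R)_1\ra$ is at most $CL^{-1/2}+C_L/R+o(1)$ in modulus. The operator $\theta+C\eps-O_R^*\theta O_R$ is nonnegative and bounded, so
\begin{equation}\label{complete}
\lim_{R\to\infty}\limsup_{N\to\infty}\|(\theta-O_R^*\theta O_R)_1P\|=0 .
\end{equation}
The symbol of $\Gamma(O_R^*\theta O_R)$ is $\iint\theta c_R^2f$, which tends to $\int\theta\rho$.

\emph{Step 4: $\Gamma(J(\kappa(D/\Lambda)\xi))$ has the symbol $\int\xi\cdot j$.} By \eqref{J} we may replace the operator by $\Gamma(J_b)$ with $J_b=J_b(\xi)$. This is bounded, by \eqref{D} and \eqref{equiv}. Take $\theta=1$ on the support of $\xi$. Then $(1-\theta)J_b=-\cD([T,\theta]J_b)=O(\ell)$. By \eqref{complete}, it remains to consider
\[
\Gamma(O_R^*\theta O_RJ_b)=\int\theta(x)\,\psi^*(U_xe_R)\,\psi(J_bU_xe_R)\,dx .
\]
The operator $\s J=U_x^*J_bU_x$ satisfies $\s T_x\s J+\s J\s T_x=2\xi(x+\eps z)\cdot(\s p-\s b)$. Differentiate $e^{-s\s T_x}\s Je^{-s\omega_N}e_R$ in $s$ and use \eqref{p1}. This gives
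\[
\s Je_R=\xi(x)\cdot\s p\,\omega_N^{-1}e_R+O\big(d(x)+\eta(x)+\eps\big),
\]
and the error tends to zero in $L^1(\s B)$. The symbol is therefore $\iint\xi\cdot\hat v\,c_R^2f$, and we let $R\to\infty$.

\emph{Step 5: the energy.} Let $0\le\theta\le1$. Choose $F\in C_c^\infty(0,\infty)$ with $F(t)^2\le t$ and $F(\omega_N)=\omega_N^{1/2}$ on the support of $c_R$. By \eqref{p1},
\[
\la\Gamma(T)\ra\ge\big\la\Gamma\big(F(T)O_R^*\theta O_RF(T)\big)\big\ra=\big\la\hat f\big(\theta,|\omega^{1/2}e_R\ra\la\omega^{1/2}e_R|\big)\big\ra+o(1).
\]
The operator on the right has the symbol $\iint\theta c_R^2\omega f$. For test functions $\varphi,\xi,\xi'$, completing the square gives
\begin{gather*}
N^{-2}\sum_{i<j}\Phi_N(x_i-x_j)\ge\Gamma(\Phi_N*\varphi)-\tfrac12\int\varphi\,\Phi_N*\varphi-C\Lambda/N,\\
\eps^4H_f\ge\hat E(\xi)+\hat B(\xi')-\tfrac12\|\xi\|_2^2-\tfrac12\|\xi'\|_2^2 .
\end{gather*}
We add the three inequalities, pass to symbols, and optimize over $\theta,R,\varphi,\xi,\xi'$. The result is $\mathcal E\le\s h$.\qed

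\subsection{Proof of Lemma~\ref{l:motion}}

For the fields we take $X^K=\dot X$ and use \eqref{maxwell} and Step 4 above. It remains to treat $X=\hat f(\theta,\s c)$. Let $\s w_j\s c$ be the operator with kernel
\[
\frac{v_j+v_j'}{\omega_N(v)+\omega_N(v')}\,\s c(v,v').
\]
Then $[\omega_N,\s c]=[\s p_j,\s w_j\s c]$. On any bounded set of momenta, the vector $\s w(v,v')$ of these factors satisfies $|\s w|\le c_0<1$.

\emph{Step 1: a commutator formula.} Let $\beta(x)$ be either $1$ or a linear field in the annihilation operators with $[\beta(x),A^\circ(x)]=O(\eps^2)$. Let $\mathcal Y=\int\theta(x)n_x[\s c]\beta(x)\,dx$. By linearity we may take $\s c=|e'\ra\la e|$. Write $n_x^{(1)}$ for $n_x$ without the first particle. Then $\la\dot{\mathcal Y}\ra=\mathrm{I}+\mathrm{II}+\mathrm{III}+\mathrm{IV}+o(1)$, where
\begin{align*}
\mathrm I&=\int\theta\,\big\la E_l^\circ\,n_x[\nabla_l\s c]\,\beta+n_x[\s c]\,i[H_f,\beta]\big\ra dx,\\
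\mathrm{II}&=\int\theta\,\big\la n_x^{(1)}[\s c_{x-x_1}]\,\beta\big\ra dx,\qquad\qquad
\mathrm{III}=i\eps^{-4}\int\theta\,\big\la n_x^{(1)}[\s c]\,[T_1,\beta]\big\ra dx,\\
\mathrm{IV}&=\frac i\eps\int\theta\,\Big(\la\psi(U_x\s T_xe')\Psi,\psi(U_xe)\beta\Psi\ra-\la\psi(U_xe')\beta^*\Psi,\psi(U_x\s T_xe)\Psi\ra\Big)dx .
\end{align*}
The four terms come from the field energy, the Coulomb potential, the kinetic energy of the other particles, and the kinetic energy of the observed particle. In IV we have commuted $\beta$ with $U_x\s cU_x^*$, at a cost $O(\eps)$. If $\s T_x$ is replaced by $\omega_N$, then \eqref{grad} turns IV into
\begin{equation}\label{transport}
\int\Big\la n_x[\s w_j\s c]\,\partial_j(\theta\beta)-\theta\,\partial_jA_l^\circ\,n_x[\nabla_l(\s w_j\s c)]\,\beta\Big\ra dx+o(1).
\end{equation}
The difference between IV and \eqref{transport} is controlled by Lemma~\ref{l:flux}.

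\emph{Step 2: the kinetic equation.} Take $\beta=1$. Then $\mathrm{III}=0$. Let $\Phi^K=(1-\chi(K\cdot))\nabla\Phi$. By \eqref{coul},
\[
\mathrm{II}=\la X_{\rm C}^K\ra+O(K^{-1})+o(1),\qquad X_{\rm C}^K=-\int\theta(x)\,\Gamma\big(\Phi_l^K(x-\cdot)\big)\,n_x[\nabla_l\s c]\,dx .
\]
Lemma~\ref{l:flux} now gives
\begin{equation}\label{kin}
\la\dot X\ra=\Big\la\hat f(\partial_j\theta,\s w_j\s c)+X_{\rm C}^K+\int\theta\,\mathcal L_x\,dx\Big\ra+O(K^{-1}+\mu^{-1/4})+o(1),
\end{equation}
with
\[
\mathcal L_x=E_l^\circ\,n_x[\nabla_l\s c]-\partial_jA_l^\circ\,n_x[\nabla_l(\s w_j\s c)]+n_x\big[i[\s L_x,\s c]\big].
\]
We have $\eps^{-1}\s A^{(\mu)}(z)=(\s g_j(\eps D,z)\partial_jA)(x)$, where
\[
\s g(q,z)=\chi(q/\mu)\,z\int_0^1e^{itq\cdot z}dt-\frac{iq}{|q|^2}\big(\chi(q/\mu)-\chi(q)\big).
\]
This function is smooth and compactly supported in $q$, and $\s g(0,z)=z$. Let $F_\nu$ run through the components of $\kappa(D/\Lambda)\hat E$ and $\nabla A$. A Fourier transform in $q$ gives
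\[
\mathcal L_x=\sum_\nu\int(F_\nu)_{\le2\mu/\eps}(x+\eps y)\,n_x[\s k_\nu(y)]\,dy .
\]
The $\s k_\nu$ are Schwartz functions with values in $\mathcal C$ and fixed momentum support, and they converge as $N\to\infty$. With \eqref{loc} and $\mu=4$, this already shows that $\|P\dot XP\|\le C$.

The integral $\bar{\s k}_\nu=\int\s k_\nu(y)dy$ is the value at $q=0$ and does not depend on $\mu$. To compute it, let $\varphi=\s c^\flat$, write $\{\cdot,\cdot\}$ for the anticommutator, and use
\[
\int_0^\infty e^{-s\omega}\{z_j,\s p_l\}e^{-s\omega}ds=\tfrac12\{z_j,\hat v_l(\s p)\},\qquad
\big(\tfrac i2[\{z_j,\hat v_l(\s p)\},\s c]\big)^\flat=-\partial_j(\hat v_l\varphi).
\]
In the limit, $\bar{\s k}_\nu^\flat=\partial_l\varphi$ for the component $E_l$. For the component $\partial_jA_l$,
\[
\bar{\s k}_\nu^\flat=\partial_j(\hat v_l\varphi)-\partial_l(\hat v_j\varphi)=\hat v_l\partial_j\varphi-\hat v_j\partial_l\varphi .
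\]
These are the coefficients of the Lorentz force $(E^\perp+\hat v\times B)\cdot\nabla\varphi$. We define
\[
X^K=\hat f(\partial_j\theta,\s w_j\s c)+X_{\rm C}^K+\sum_\nu\int\theta(x)\,(F_\nu)_{\le K}(x)\,n_x[\bar{\s k}_\nu]\,dx .
\]
The operators $(F_\nu)_{\le K}(x)P$ and $\Gamma(\Phi^K(x-\cdot))$ are Lipschitz in $x$, uniformly in $N$. Using a fine partition of unity, we see that $X^K$ has a symbol. It is $\s v_X$ with $E^\perp$, $B$, $\nabla\Phi$ replaced by $E^\perp_{\le K}$, $B_{\le K}$, $\Phi^K$. It converges boundedly to $\s v_X$.

The same Lipschitz bound shows that the frequencies below $K$ in $\int\theta\mathcal L_x$ give the last term of $X^K$, up to $o(1)$. It remains to show that, for fixed $\mu$, the time integral of the other frequencies vanishes when $N\to\infty$ and then $K\to\infty$. The lemma then follows from \eqref{kin} on letting $\mu\to\infty$.

\emph{Step 3: high frequencies average out.} Reordering a field $(F_\nu)_{\le2\mu/\eps}$ and $n_x$ costs $O(\eps)$. So the remaining terms are integrals over $y$ of the operators
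\[
\mathcal X[\s c,\s m]=\int\theta(x)\,n_x[\s c]\,(\s m(D)\hat\alpha_l)(x)\,dx
\]
and of their adjoints. Here $\s c$ is $\s k_\nu(y)$ or its adjoint, and
\[
\s m(k)=\s m_0(k)\,\kappa(k/\Lambda)\,\big(\chi(\eps k/2\mu)-\chi(k/K)\big)\,e^{i\eps k\cdot y}.
\]
Since $\|P\mathcal XP\|\le C\|\s c\|_{\mathfrak S^1}$, we may fix $y$ by dominated convergence.

Apply Step 1 with $\beta=i|D|^{-1}\s m(D)\hat\alpha_l$. With $\hat k=k/|k|$,
\[
i[H_f,\beta]=\s m(D)\hat\alpha_l,\qquad\partial_j\beta=-(\hat k_j\s m)(D)\hat\alpha_l .
\]
In $L^2(\s B)$, the vectors $\beta\Psi$ and $\beta^*\Psi$ have norm at most $CK^{-1}+C_\mu\eps$, and their gradients have norm at most $C_\mu$. The Gagliardo--Nirenberg inequality gives
\begin{equation}\label{GN}
\tn{\beta\Psi}+\tn{\beta^*\Psi}\le C_\mu K^{-1/4}+o(1).
\end{equation}
We estimate the error terms in turn.
\begin{itemize}
\item The terms containing $E^\circ$, $\nabla A^\circ$ or $\nabla\theta$ are $O(K^{-1})$, by \eqref{loc}.
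\item The difference between IV and \eqref{transport} is bounded by Lemma~\ref{l:flux} and \eqref{GN}.
\item In II we fix $x_1$ as well as $A$, and use \eqref{coul} and $|y|^{-2}\in L^{4/3}_{\rm loc}$. The argument for \eqref{GN} then gives the same bound.
\item In III we have $[T_1,\beta(x)]=\eps^4J_1(g(\cdot-x))$. The field $g$ is divergence-free. Up to a translation by $\eps y$, its Fourier transform is a symbol of order $-1$ supported in $K\le|k|\le4\mu/\eps$. A dyadic decomposition gives $\|\la\cdot\ra^3g\|_1\le C/K$ and $\|\la\cdot\ra^3\nabla_\eps g\|_1\le C_\mu$. Thus $\mathrm{III}=i\la J_1(\xi)\ra$ with $\xi(x_1)=\int\theta(x)n_x^{(1)}[\s c]g(x_1-x)dx$, and \eqref{J} gives $|\mathrm{III}|\le C/K+o(1)$.
\end{itemize}
Altogether,
\[
\la\dot{\mathcal Y}\ra=\la\mathcal X[\s c,\s m]\ra-\sum_j\la\mathcal X[\s w_j\s c,\hat k_j\s m]\ra+O(K^{-1/4})+o(1),\qquad|\la\mathcal Y\ra|\le C/K .
\]
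We integrate in time and iterate $n$ times. Up to an error $C_{n,\mu}K^{-1/4}+o(1)$, the time integral of $\mathcal X[\s c,\s m]$ equals that of
\[
\sum_{j_1,\dots,j_n}\mathcal X\big[\s w_{j_1}\cdots\s w_{j_n}\s c,\ \hat k_{j_1}\cdots\hat k_{j_n}\s m\big].
\]
For kernels with fixed support, the trace norm is bounded by the $H^4(\R^6)$ norm. Since $|\hat k|=1$, the Cauchy--Schwarz inequality bounds the expectation of this sum by
\[
C\|\s w^{\otimes n}\s c\|_{H^4}\le Cn^4c_0^{\,n}.
\]
We let $N$, $K$ and $n$ tend to infinity, in this order.\qed

\section{Estimates concerning the Vlasov--Maxwell equations}\label{s:VM}

\subsection{Proof of Lemma~\ref{l:ws}}

Let $(f,F)$ be the weak solution and $(\bar f,\bar F)$ the classical one, where $F=(E,B)$. In this subsection $g=f-\bar f$ and $G=F-\bar F$. We write $\mathcal K[F]=E+\hat v\times B$ and $\mathcal MF=(\curl B,-\curl E)$. Then
\begin{equation}\label{diff}
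\partial_tg+\hat v\cdot\nabla_xg=-\nabla_v\cdot\big(\mathcal K[\bar F]g+\mathcal K[G]f\big).
\end{equation}
Let $R_0\ge1$ bound the momenta in the support of $\bar f$ on $[0,t_0]$. Suppose $\varphi$ is supported in $|v|\le R_0+1$. We transport it backwards with the Lipschitz flow of $\bar F$ and use it as a test function in \eqref{diff}. Since $f$ is bounded,
\begin{equation}\label{dual}
\Big|\iint g_t\varphi\Big|\le C\|\varphi\|_{H^1(\R^6)}\,I(t),\qquad I(t)=\int_0^t\|G_s\|_2\,ds .
\end{equation}

We subtract from $G$ the fields that accompany uniformly moving charges. Let
\[
\s N(k,v)=i\,\frac{\big(-k+(\hat v\cdot k)\hat v,\ k\times\hat v\big)}{|k|^2-(\hat v\cdot k)^2}\,(1-\chi(k)).
\]
For bounded $v$ this is a smooth symbol of order $-1$ with an integrable kernel. It satisfies
\[
-i(\hat v\cdot k)\s N=\mathcal M(k)\s N-(1-\chi(k))(\hat v,0).
\]
Let $\zeta$ increase smoothly from $0$ to $1$ on $[0,1]$. On a short interval $[0,t_1]$, define
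\[
\varsigma(t,v)=1-\zeta(|v|-R_0-t/t_1),\qquad\widetilde F=\bar F+\int\varsigma\,\s N(D,v)\,g\,dv,\qquad j_\varsigma=\int\varsigma\hat vf\,dv .
\]
Then $\|\widetilde F\|_\infty\le C_1$ with $C_1$ independent of $t_1$, and \eqref{dual} gives $\|\widetilde F-\bar F\|_2\le CI$. Since $\varsigma=1$ on the support of $\bar f$, equation \eqref{diff} yields $\partial_t\widetilde F=\mathcal M\widetilde F-(j_\varsigma,0)+S$, where
\[
S=\int\Big(\nabla_v(\varsigma\s N)\cdot\big(\mathcal K[\bar F]g+\mathcal K[G]f\big)+\partial_t\varsigma\,\s Ng+\varsigma\,\chi(D)(\hat v,0)g\Big)dv .
\]
By \eqref{dual} and duality, $\|S\|_2\le C(I+\|G\|_2)$.

The energy of the fast particles is measured by the radial function $w(t,v)\ge0$ with $w(t,0)=0$ and $\nabla_vw=(1-\varsigma)\hat v$. It satisfies $\partial_tw\le-t_1^{-1}\omega'(R_0)(1-\varsigma)$, and $\omega-w$ is independent of $v$ for large $|v|$. Consider
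\[
\mathcal Q=\tfrac12\|F-\widetilde F\|_2^2+\iint wf=\mathcal E(f,F)-\la F,\widetilde F\ra+\tfrac12\|\widetilde F\|_2^2-\iint(\omega-w)f .
\]
The last three terms can be differentiated in time. For the first two of them we mollify in $x$, and use $j\in L^{4/3}$, $j_\varsigma\in L^2$ and $\widetilde F\in L^2\cap L^\infty$. For the third we use the Vlasov equation and conservation of mass, which give $\frac d{dt}\iint(\omega-w)f=\la j_\varsigma,E\ra-\iint f\,\partial_tw$. Since $\mathcal E(t)\le\mathcal E(0)$ and $\mathcal Q(0)=0$,
\[
\mathcal Q(t)\le\int_0^t\Big(\iint f\big((1-\varsigma)\hat v\cdot\widetilde E+\partial_tw\big)-\la S,F-\widetilde F\ra\Big)ds .
\]
For $t_1\le\omega'(R_0)/C_1$ the first term is nonpositive. From $I'\le\|F-\widetilde F\|_2+CI$ we get $I(t)\le C\int_0^t\mathcal Q^{1/2}$. Hence $\mathcal Q(t)\le C\int_0^t\mathcal Q$, so $\mathcal Q=0$ and $G=0$ on $[0,t_1]$. Then $g=0$, by \eqref{dual} applied with an arbitrary momentum bound. The classical solution conserves its energy, so the argument can be repeated with the same step $t_1$ up to time $t_0$.\qed

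\subsection{Proof of Proposition~\ref{p:data}}

For the photons take the coherent state with mode function $\eps^{-2}\alpha_0\mathbf 1(|k|\ge1/N)$. It satisfies \eqref{cb}, and its field energy converges to $\frac12\|\bar E_0^\perp\|^2+\frac12\|\bar B_0\|^2$. In this state $A$ is the vacuum field plus an admissible $\bar A_N$, where $\|\nabla\bar A_N\|_2\le\|\bar B_0\|_2$ and $\bar A_N\to\bar A_0$ uniformly.

Let $\phi_{x,v}$ be the Gaussian wave packet of width $\sqrt\eps$ with position $x$ and momentum $v+\bar A_0(x)$. Put
\[
\gamma=N\iint\bar f_0(x,v)\,|\phi_{x,v}\ra\la\phi_{x,v}|\,dx\,dv .
\]
Then $0\le\gamma\le1$ and $\Tr\gamma=N$. By \cite{Li}, there is a mixture of Slater determinants whose one-particle density matrix is $\gamma$ and whose two-particle density matrix is at most $(1-\mathrm{Ex})\,\gamma\otimes\gamma$, where $\mathrm{Ex}$ exchanges the particles.

In this state the variance of $\Gamma(O)$ is at most $\|O\|^2/N$ for $O\ge0$. Adding a constant to $\Op\phi$, we obtain \eqref{ca}. The pair density is at most the product of the one-particle densities, and the difference has integral $N$. So the Coulomb energy per particle differs from the direct term by at most $\|\Phi_N\|_\infty/N\to0$, and it converges to the classical value.

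For the kinetic energy we use $\la T\ra\le(\la Q\ra+\la\Theta(Q)\ra)^{1/2}$ in the product of $\phi_{x,v}$ with the coherent state. Here
\[
\la Q\ra=v^2+m_N^2+\sigma_N^2+o(1)=\omega(v)^2+o(1).
\]
The proof of Lemma~\ref{l:good} applies with $\cH$ replaced by $\eps^4H_f$ and $\Psi=\Omega$. It shows that the vacuum field is good with probability $1-O(N^{-60})$. Adding $\bar A_N$ only increases $C_0$. By Lemma~\ref{l:T} and $\|\Theta(Q)\|\le CN^{2/3}$, we get $\la\Theta(Q)\ra\to0$. These estimates are uniform on the support of $\bar f_0$, and \eqref{cc} follows.\qed

\begin{thebibliography}{99}\small
\bibitem{AT} L. Ambrosio, D. Trevisan, Well-posedness of Lagrangian flows and continuity equations in metric measure spaces, Anal. PDE 7 (2014).
\bibitem{AF} Z. Ammari, M. Falconi, Bohr's correspondence principle for the renormalized Nelson model, SIAM J. Math. Anal. 49 (2017).
\bibitem{AFH} Z. Ammari, M. Falconi, F. Hiroshima, Towards a derivation of classical electrodynamics of charges and fields from QED, arXiv:2202.05015.
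\bibitem{AL} Z. Ammari, Q. Liard, On uniqueness of measure-valued solutions to Liouville's equation of Hamiltonian PDEs, Discrete Contin. Dyn. Syst. 38 (2018).
\bibitem{AN} Z. Ammari, F. Nier, Mean field limit for bosons and infinite dimensional phase-space analysis, Ann. Henri Poincar\'e 9 (2008).
\bibitem{BCFFS} V. Bach, T. Chen, J. Faupin, J. Fr\"ohlich, I. M. Sigal, Effective dynamics of an electron coupled to an external potential in non-relativistic QED, Ann. Henri Poincar\'e 14 (2013).
\bibitem{BG} N. Barashkov, M. Gubinelli, A variational method for $\Phi^4_3$, Duke Math. J. 169 (2020).
\bibitem{BP} I. Ben Porat, From the Maxwell--Schr\"odinger equation to the Euler--Maxwell equation in the semiclassical limit, arXiv:2610.11199.
\bibitem{BGP} F. Bouchut, F. Golse, C. Pallard, Nonresonant smoothing for coupled wave + transport equations and the Vlasov--Maxwell system, Rev. Mat. Iberoam. 20 (2004).
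\bibitem{CM} D. Cioranescu, F. Murat, A strange term coming from nowhere, in: Topics in the Mathematical Modelling of Composite Materials, Birkh\"auser, 1997.
\bibitem{DL} R. J. DiPerna, P.-L. Lions, Global weak solutions of Vlasov--Maxwell systems, Comm. Pure Appl. Math. 42 (1989).
\bibitem{FLLM} M. Falconi, J. Lampart, N. Leopold, D. Mitrouskas, Renormalized Bogoliubov theory for the Nelson model, arXiv:2305.06722.
\bibitem{Fu} S. Futakuchi, The effective mass of the Pauli--Fierz electron: a cutoff-independent lower bound and the breakdown of mass renormalization, arXiv:2610.34125.
\bibitem{GS} R. Glassey, W. Strauss, Singularity formation in a collisionless plasma could occur only at high velocities, Arch. Ration. Mech. Anal. 92 (1986).
\bibitem{Go} F. Golse, The mean-field limit for a regularized Vlasov--Maxwell dynamics, Comm. Math. Phys. 310 (2012).
\bibitem{Gr} L. Gross, Logarithmic Sobolev inequalities, Amer. J. Math. 97 (1975).
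\bibitem{HL} M. Hairer, C. Labb\'e, A simple construction of the continuum parabolic Anderson model on $\R^2$, Electron. Commun. Probab. 20 (2015).
\bibitem{HH} T. Hidaka, F. Hiroshima, Self-adjointness of semi-relativistic Pauli--Fierz Hamiltonian, arXiv:1402.2024.
\bibitem{JL} L. Jougla, N. Leopold, Classical limit of the Pauli--Fierz dynamics, arXiv:2605.00228.
\bibitem{La} D. Lazarovici, A particle approximation for the relativistic Vlasov--Maxwell dynamics, arXiv:1602.07251.
\bibitem{Le} N. Leopold, Derivation of the Maxwell--Schr\"odinger and Vlasov--Maxwell equations from non-relativistic QED, arXiv:2411.07085.
\bibitem{LP} N. Leopold, P. Pickl, Derivation of the Maxwell--Schr\"odinger equations from the Pauli--Fierz Hamiltonian, SIAM J. Math. Anal. 52 (2020).
\bibitem{LS} N. Leopold, C. Saffirio, Derivation of the Vlasov--Maxwell system from the Maxwell--Schr\"odinger equations with extended charges, Forum Math. Sigma 14 (2026), e17.
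\bibitem{Li} E. H. Lieb, Variational principle for many-fermion systems, Phys. Rev. Lett. 46 (1981).
\bibitem{LL} E. H. Lieb, M. Loss, Self-energy of electrons in non-perturbative QED, in: Differential Equations and Mathematical Physics, AMS/IP, 2000.
\bibitem{LSe} E. H. Lieb, R. Seiringer, The Stability of Matter in Quantum Mechanics, Cambridge University Press, 2010, Chapter 4.
\bibitem{OAI} OpenAI, Global classical solutions of the three-dimensional relativistic Vlasov--Maxwell system, preprint (2026), github.com/openai/math.
\bibitem{Re} G. Rein, Global weak solutions to the relativistic Vlasov--Maxwell system revisited, Commun. Math. Sci. 2 (2004).
\bibitem{Ta} M. Talagrand, Transportation cost for Gaussian and other product measures, Geom. Funct. Anal. 6 (1996).
\bibitem{We} V. F. Weisskopf, On the self-energy and the electromagnetic field of the electron, Phys. Rev. 56 (1939).
\end{thebibliography}
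\end{document}
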